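# Uniformization of complete Kähler manifolds with nonnegative bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which complex manifolds carry a complete Kähler metric of nonnegative holomorphic bisectional curvature. They are exactly the quotients of $\mathbb C^k\times N$, with $N$ a compact Hermitian symmetric space, by discrete groups of holomorphic isometries acting freely. No assumption is made on dimension, topology, volume growth or upper curvature bounds, and the curvature need not be positive anywhere.

## 1. Introduction

Write $\mathrm{BK}$ for holomorphic bisectional curvature. Yau conjectured that a complete noncompact Kähler manifold with $\mathrm{BK}>0$ is biholomorphic to $\mathbb C^n$. For $\mathrm{BK}\ge0$ he predicted a vector bundle over a compact Hermitian symmetric space (see the introduction of [NT]).

### Previous results

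- Mok [M] classified the compact manifolds with $\mathrm{BK}\ge0$.
- Ni–Tam [NT] split off the compact factor of the universal cover, and proved Steinness under extra hypotheses.
- Liu [L3] proved that $\mathrm{BK}\ge0$ and maximal volume growth imply $X\cong\mathbb C^n$. See also Chau–Tam [CT] and Lee–Tam [LT].
- Datar–Pingali–Seshadri [DPS1] uniformized surfaces with $\mathrm{BK}>0$ that are strongly Stein, contractible and simply connected at infinity (SCI).
- Wu [W] showed that an SCI surface with nonnegative Ricci and orthogonal bisectional curvature is contractible and homeomorphic to $\mathbb R^4$. This removes contractibility from the hypotheses of [DPS1].
- Datar–Pingali–Seshadri [DPS2] proved that $\mathrm{BK}>0$ implies $\int\mathrm{Ric}^n<\infty$ and that $\pi_1$ is finite. They announce a proof of the $\mathrm{BK}>0$ conjecture for $n=2$, and report that OpenAI has announced a claimed proof in all dimensions.

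I know the last announcement only through [DPS2]. I do not use it, and I claim no priority for the case $\mathrm{BK}>0$.

### New results

This paper settles the nonnegative case, for every fundamental group.

**Theorem A.** *A connected complex manifold admits a complete Kähler metric with $\mathrm{BK}\ge0$ if and only if it is biholomorphic to $(\mathbb C^k\times N)/\Gamma$. Here $N$ is a Hermitian symmetric space of compact type or a point, and $\Gamma$ is a discrete group of holomorphic isometries of the product of the flat and symmetric metrics, acting freely.*

**Theorem B.** *Let $(X^n,g)$ be a complete noncompact Kähler manifold with $\mathrm{BK}\ge0$ whose restricted holonomy group acts irreducibly on the real tangent space. Then:*

1. *$X$ has a smooth strictly plurisubharmonic exhaustion with bounded gradient.*
2. *There is a Kähler–Ricci flow $g(t)$, $0\le t<\infty$, of complete metrics with $\mathrm{BK}\ge0$ and $g(0)=g$.*
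3. *There is a biholomorphism $X\to\mathbb C^n$ conjugating the group $G$ of holomorphic isometries of $g$ into $U(n)$.*

These statements are not formal consequences of the positive case. Reaching a positively curved metric requires the flow in (2), which starts from possibly collapsed data with unbounded curvature. Passing to quotients requires the linearization in (3), and compact group actions on $\mathbb C^n$ are not linearizable in general.

**Corollary C.** *Let $X$ be a complete noncompact Kähler manifold with $\mathrm{BK}\ge0$.*

1. *$X$ is diffeomorphic to a vector bundle over a compact manifold, and $\pi_1(X)$ is finitely generated and virtually abelian.*
2. *If $\mathrm{BK}>0$ at one point, then $X\cong\mathbb C^n$.*
3. *A simply connected such surface is $\mathbb C^2$ or $\mathbb P^1\times\mathbb C$. An SCI such surface is $\mathbb C^2$.*

Thus for $\mathrm{BK}\ge0$, Wu's homeomorphism becomes a biholomorphism, and the hypotheses of dimension two, SCI, strong Steinness and strict positivity all disappear from the classification. Wu's topological theorem also allows some metrics whose holomorphic sectional curvature is negative somewhere. Those metrics are not treated here.

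### Sources of ideas

Section 3 is inspired by the finite-mass weights of [DPS1, DPS2] and by Demailly's approximation theorem. Section 5 combines Poletsky's disc functionals, the envelope method of Alvarez–Lasry–Lions, and an expression for the flow suggested by Ustinovskiy's work [U]. Section 6 uses the dynamical viewpoint of [CT], Cao's analysis of eternal solutions [C], and Liu's idea [L3] of lifting a vector field by Nakano positivity.

## 2. Conventions and tools

We write $dd^c=\sqrt{-1}\,\partial\bar\partial$, $\Delta=\operatorname{tr}dd^c$ and $R=\operatorname{tr}\mathrm{Ric}$. The flow is $\partial_t\omega=-\mathrm{Ric}$, and $\square=\partial_t-\Delta_{g(t)}$. Plurisubharmonic (psh) functions are not identically $-\infty$. Positive constants $c,C$ may change from line to line. Fix $p\in X$ and put
$$r=d(p,\cdot),\qquad M_u(x,s)=\max_{\bar B(x,s)}u,\qquad M_u(s)=M_u(p,s).$$

We use freely the standard consequences of $\mathrm{Ric}\ge0$: volume comparison, the mean value and Poincaré inequalities, and the Cheng–Yau and Li–Yau estimates. We also use Shi's local estimates, Hamilton's compactness theorem and the Cheeger–Gromov–Taylor injectivity estimate. The following facts hold on complete Kähler manifolds with $\mathrm{BK}\ge0$.

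**(T1) Comparison.** Busemann functions are psh, and $dd^cr^2\le C\omega$ in the barrier sense. For psh $u$, the function $M_u(x,s)$ is convex in $\log s$. This is Liu's three circle theorem [L1]; its maximum principle proof applies to every psh function. In particular, psh functions bounded above are constant.

**(T2) Heat flow** [NT, Theorem 0.1]. If $u$ is continuous and psh with $|u|\le Ce^{r^2}$, then its heat evolution $P_tu$ is smooth and psh for $0<t\le t_0$, with $t_0$ independent of $u$. For sufficiently small $t$, the kernel of $dd^cP_tu$ is a parallel distribution.

**(T3) $L^2$ estimates** [D]. Let $E$ be $\mathcal O$ or $TX$. By the Demailly–Skoda theorem, $E\otimes K_X^{-1}$ is Nakano semipositive. If $v$ is psh and $dd^cv\ge\theta\ge0$ with $\theta$ continuous, then a $\bar\partial$-closed $E$-valued $(0,1)$-form $\alpha$ equals $\bar\partial f$, with
$$\int|f|^2e^{-v}\le\int|\alpha|_\theta^2e^{-v},$$
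whenever the right side is finite. This also holds for incomplete metrics on Stein manifolds, and with $e^{-v}$ replaced by a line bundle metric.

If $v$ is bounded and strictly psh near finitely many points, adding cut-off logarithmic poles gives holomorphic functions in $L^2(e^{-mv})$ with prescribed jets of order $\le cm$ at those points, for large $m$. We call this *interpolation*.

**Lemma 2.1.** *Let $u$ be psh on a Kähler manifold with $\mathrm{BK}\ge0$. Put $h(d)=\varepsilon d^2/(\eta^2-d^2)$. On an open set of points $x$ for which $\bar B(x,\eta)$ is compact, the function*
$$u^h(x)=\sup_{d(x,y)<\eta}\{u(y)-h(d(x,y))\}$$
*is psh. Where the maximizers satisfy $d(x,y)\ge\eta'$ and $\mathrm{BK}\ge\kappa>0$ on $B(x,\eta')$, we have $dd^cu^h\ge c(\varepsilon,\eta,\eta',\kappa)\,\omega$. On a complete manifold, $M_u(\cdot,\eta)$ is continuous and psh.*

*Proof.* It suffices to bound from below the Levi form of a smooth function touching $u^h$ from above at $x$. If $x$ is a maximizer, that function also touches $u$ from above.

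Otherwise let $\gamma$ be a minimal geodesic from $x$ to a maximizer $y$. Parallel transport a unit vector $v$ along $\gamma$, and choose a smooth family of holomorphic discs $\zeta\mapsto\gamma_\zeta(a)$ tangent to this field. The length $L(\zeta)$ of $\gamma_\zeta$ satisfies $dL(0)=0$. The second variation formula gives
$$L_{\zeta\bar\zeta}(0)=-c\int_\gamma\mathrm{BK}(v,\dot\gamma),$$
the boundary terms vanishing because holomorphic discs are harmonic. If $x_\zeta,y_\zeta$ are the endpoints, then $u^h(x_\zeta)\ge u(y_\zeta)-h(L(\zeta))$, with equality at $0$. This proves both Levi form bounds.

For the last assertion let $\varepsilon\downarrow0$. Continuity follows from (T1). ∎

In Sections 3–6, $X$ satisfies the hypotheses of Theorem B.

## 3. A plurisubharmonic exhaustion

### 3.1. Functions of minimal growth

For integers $i\ge2$ define
$$m_i=\inf\Big\{\sup_X\frac{u}{1+r/i}: u\text{ psh},\ M_u(1)=0,\ M_u(2)=1\Big\},\qquad w_i=m_i(1+r/i).$$
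A Busemann function shows $m_i\le i$, and (T1) gives $m_i\ge\frac12\log_2i$. Hence $\log(2+r)\le Cw_i$.

Suppose $u\le d\,w_i$ is psh and $s\ge0$. Normalize $M_u(\cdot,s)$ and use it as a competitor for $m_i$. This gives
$$M_u(s+2)-M_u(s+1)\le d(1+s/i)+M_u(1)_-/m_i.\tag{3.1}$$

Fix a nonprincipal ultrafilter, and take all limits in $i$ along it.

- Let $\mathcal P_d$ be the set of psh functions that are $L^1_{loc}$ limits of psh functions $u_i\le(d+o(1))w_i$.
- Let $\mathcal A_d$ be the vector space of locally uniform limits of holomorphic functions $f_i$ with $\log|f_i|\le(d+o(1))w_i$.

We call the $u_i$ and $f_i$ *approximants*. Clearly $\mathcal A_d\mathcal A_e\subset\mathcal A_{d+e}$, and $\log|f|\in\mathcal P_d$ for $0\ne f\in\mathcal A_d$.

By Hartogs' lemma and (T1), $u_i\to u$ implies $M_{u_i}(\cdot,s)\to M_u(\cdot,s)$ locally uniformly for $s>0$. So $\mathcal P_d$ is stable under $u\mapsto M_u(\cdot,s)$. It is also stable under maxima and addition of constants, and it is closed in $L^1_{loc}$ by a diagonal argument.

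By (3.1), the set
$$\mathcal N=\{u\in\mathcal P_1:M_u(1)=0\}$$
is compact, and $M_u(s+1)\le s+1$ on it. It contains a nonconstant function, namely the limit of near-minimizers for $m_i$.

Let $\varphi\in\mathcal N$ be the regularized supremum of $\mathcal N$. Then $\varphi\ge0$. Since $M_u(\cdot,s)-M_u(s+1)\in\mathcal N$ for $u\in\mathcal N$, we obtain
$$M_u(x,s)\le M_u(1)+d\,(\varphi(x)+s+1)\qquad(u\in\mathcal P_d).\tag{3.2}$$

**Lemma 3.1.**

(a) *$\dim\mathcal A_d\le C(1+d)^n$.*

(b) *If $u\in\mathcal P_d$ is nonconstant, then $v=P_tM_u(\cdot,1)$ is strictly psh for small $t$. It lies in $\mathcal P_d$, with approximants converging smoothly on compact sets.*

(c) *Let $u\in\mathcal P_d$ have approximants $u_i$, and let $f_i$ be holomorphic with $\int|f_i|^2e^{-2u_i}\le1$. Then $f=\lim f_i$ lies in $\mathcal A_{d+C}$, and*
$$|f(x)|^2\le Ce^{2M_u(x,1)}/\operatorname{vol}B(x,1).$$
*Here $C$ is independent of $u$ and $d$.*

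*Proof.* (a) Take $k$ with $k\log2>d+1$. If approximants $f_i$ vanish to order $k$ at $p$, then (T1) and (3.1) with $s=0$ force $f_i\to0$.

Now take more elements of $\mathcal A_d$ than the dimension of the space of $(k-1)$-jets. For each $i$, some linear combination of their approximants, with unit coefficient vector, vanishes to order $k$. The limit is a nontrivial linear relation.

(b) By (3.1) and (T1), $|M_{u_i}(\cdot,1)|\le C(1+r)^3$ uniformly. So $P_tM_{u_i}(\cdot,1)$ are approximants converging smoothly to $v$.

By (T2) and irreducibility, $v$ is strictly psh or pluriharmonic. In the second case $v\le C(1+r)$ implies that the psh function $|\partial v|^2$ is bounded, hence constant. Then $\partial v$ is parallel, hence zero. So $u\le v$ is bounded above, a contradiction.

(c) Use the mean value inequality, the bound $\operatorname{vol}B(x,1)\ge c(1+r)^{-2n}$, and $\log(2+r)\le Cw_i$. ∎

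By (b), (c) and interpolation, $\mathcal A=\bigcup_d\mathcal A_d$ realizes arbitrary finite jets on finite sets. Choose $F=(F_1,\dots,F_n)\in\mathcal A^n$ with
$$\sigma=dF_1\wedge\dots\wedge dF_n\not\equiv0.$$
We can make $\sigma$ nonzero at any given point. Since $\mathrm{Ric}\ge0$, the function $\log|\sigma|$ is psh. By the gradient estimate it lies in some $\mathcal P_d$.

### 3.2. Properness

**Proposition 3.2.** *The function $\varphi$ is proper.*

*Proof.* Suppose that $x_j\to\infty$ and $\varphi(x_j)\le C$. By (3.2), $F$ and $\nabla F$ are uniformly bounded on $B(x_j,10)$. Put
$$\ell_j=1+M_{\log|\sigma|}(x_j,1)_-.$$

**Step 1.** *There are $y_j\in B(x_j,2)$ with $\sigma(y_j)\ne0$, and radii $s_j\le1$, such that*
$$|F-F(y_j)|\ge\varepsilon_j:=e^{-C\ell_j}\quad\text{on }\partial B(y_j,s_j).\tag{3.3}$$

By the mean value inequality, $|\sigma|\ge ce^{-\ell_j}$ on a fraction at least $ce^{-2\ell_j}$ of $B(x_j,2)$. By Bochner's formula, $|\nabla^2F|^2$ has bounded average on $B(x_j,4)$. The weak maximal inequality therefore gives a point $y_j$ of that subset such that the average of $|\nabla^2F|^2$ on $B(y_j,s)$ is at most $Ce^{2\ell_j}$ for all $s\le1$.

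Choose a matrix $\Lambda$, of norm at most $Ce^{\ell_j}$, so that $\tilde F=\Lambda(F-F(y_j))$ has isometric differential at $y_j$. Sum the Poincaré inequality over dyadic radii. On $B(y_j,s)$, the Gram matrix of the real components of $\nabla\tilde F$ then differs from the identity by at most $Ce^{3\ell_j}s$ on average. The average of $s^2|\nabla^2\tilde F|^2$ is at most $Ce^{4\ell_j}s^2$.

For $s_j=ce^{-3\ell_j}$ with $c$ small, $\tilde F$ is thus a harmonic almost splitting map from $B(y_j,4s_j)$ to $\mathbb R^{2n}$. By Cheeger–Colding [CC], such a map on a $2n$-manifold with $\mathrm{Ric}\ge0$ distorts distances in $B(y_j,2s_j)$ by at most $s_j/2$. This proves (3.3).

The component of $\{|F-F(y_j)|<\varepsilon_j\}$ through $y_j$ maps properly, hence onto the Euclidean ball of radius $\varepsilon_j$. Since $|\sigma|$ is bounded there, volume doubling gives
$$\operatorname{vol}B(x,1)\ge e^{-C\ell_j}\qquad(x\in B(x_j,1)).\tag{3.4}$$

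**Step 2.** *We have $\ell_j\to\infty$.*

Otherwise infinitely many disjoint components from Step 1 have images containing a common ball. So for every $D$, some point has $D$ preimages $z_1,\dots,z_D$ at which $\sigma\ne0$. Choose $h_a\in\mathcal A$ with $h_a(z_b)=\delta_{ab}$.

Restricting to the $D$ local sheets shows that the functions $h_aF^\alpha$ are linearly independent. Hence $\dim\mathcal A_{Ck+C_D}\ge Dk^n/n!$ for all $k$. For large $D$ this contradicts Lemma 3.1(a).

**Step 3.** For $u\in\bigcup_d\mathcal P_d$ define
$$\nu(u)=\liminf_j\,\frac{-M_u(x_j,1)}{\ell_j}\in[0,\infty],$$
and write $\nu(f)=\nu(\log|f|)$ for $f\in\mathcal A$. Then $\nu(\log|\sigma|)=1$.

For $s>1$ and $0<\theta<1$, (T1) and (3.2) give
$$M_u(x_j,s)\le(1-\theta)M_u(x_j,1)+C_{u,s,\theta}.$$
So the radius $1$ in the definition of $\nu$ can be replaced by any fixed $s>1$. Together with (3.2) and the Gaussian tail bound for the heat kernel, this shows that $\nu(v)\ge\nu(u)$ in Lemma 3.1(b). By (3.4), $\nu(f)\ge\nu(u)-C$ in Lemma 3.1(c).

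*We claim that $\nu$ is upper semicontinuous on $\mathcal N$.* Let $u^k\to u$ with $\nu(u^k)\ge\beta$. Fix $m,j,k$, and let $u^k_i$ and $F^{(i)}$ be approximants. Put
$$v_i=mM_{u_i^k}(\cdot,4)+\log(1+|F^{(i)}|^2).$$
On $B(y_j,s_j)$, take a cut-off function of $|F^{(i)}-F^{(i)}(y_j)|/\varepsilon_j$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. By (3.3) it extends by zero to $X$. Correct it by (T3), using the weight $e^{-2v_i}|F^{(i)}-F^{(i)}(y_j)|^{-2n}$. We obtain a holomorphic $f_i$ with $f_i(y_j)=1$ and
$$\int|f_i|^2e^{-2v_i}(1+|F^{(i)}|^2)^{-n}\le\exp\big(C\ell_j-2mM_{u^k_i}(x_j,1)\big).$$

Normalize and apply Lemma 3.1(c). This produces $f_{j,k}$ in the finite-dimensional space
$$E=\{f\in\mathcal A_{m+C}:\nu(f)\ge m\beta-C\},$$
with $\sup_{B(p,1)}|f_{j,k}|\le C_m$ and
$$\log|f_{j,k}(y_j)|\ge mM_{u^k}(x_j,1)-C\ell_j.$$
Here $C$ is independent of $m,j,k$. Expanding $f_{j,k}$ in a fixed basis of $E$ gives
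$$mM_{u^k}(x_j,1)\le-(m\beta-C-o(1))\ell_j\qquad(j\to\infty),$$
uniformly in $k$. Let $k$, then $j$, then $m$ tend to infinity. We get $\nu(u)\ge\beta$, proving the claim.

**Step 4.** Hence $\nu$ attains its maximum $\alpha>0$ at some nonconstant $u\in\mathcal N$. The maximum is finite: otherwise $u/k\to0$ would give $\nu(0)=\infty$. By homogeneity, $\nu\le\alpha d$ on $\mathcal P_d$.

Regularize $u$ to $v$ by Lemma 3.1(b), and interpolate at $p$ using the approximants of $mv$. For every large $m$ we obtain a subspace of $\mathcal A_{m+C}$, of dimension at least $cm^n$, on which $\nu\ge m\alpha-C$. For a fixed large $C'$, this subspace meets $\mathcal A_{m-C'}$ only in $0$. Thus
$$\dim\mathcal A_{m+C}-\dim\mathcal A_{m-C'}\ge cm^n.$$
Summing gives $\dim\mathcal A_m\ge cm^{n+1}$, contrary to Lemma 3.1(a). ∎

Put $\rho=1+P_tM_\varphi(\cdot,1)$ for a small $t$. By (3.2), $|\varphi(x)-\varphi(y)|\le d(x,y)+1$. Heat kernel estimates and Lemma 3.1(b) give
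$$\rho\ge1,\qquad|\rho-\varphi|\le C,\qquad|\nabla\rho|\le C,\qquad0<dd^c\rho\le C\omega.$$
This proves Theorem B(1).

## 4. Construction of the flow

For large regular values $k$ of $\rho$, put
$$\Omega_k=\{\rho<k\},\qquad f_k=-\log(1-\rho/k),\qquad\omega^k(0)=\omega+\sqrt k\,dd^cf_k.$$
This is a complete metric of bounded geometry on $\Omega_k$, of Cheng–Yau type. The function $\log(\omega^k(0)^n/\omega^n)-(n+1)f_k$ is smooth on $\bar\Omega_k$.

Since $\rho$ is strictly psh, for each $t$ we can add to $\omega^k(0)-t\,\mathrm{Ric}(\omega^k(0))$ the $dd^c$ of a function smooth on $\bar\Omega_k$ and obtain a metric uniformly equivalent to $\omega^k(0)$. This is the existence criterion of Lott–Zhang [LZ, Theorem 4.1]. Hence the flow $g^k(t)$ exists for all time. On bounded time intervals it has bounded curvature and is uniformly equivalent to $g^k(0)$.

**Proposition 4.1.** *A subsequence of $g^k(t)$ converges smoothly on compact subsets of $X\times[0,\infty)$ to a $G$-invariant flow of complete metrics $g(t)\le g$, with $g(0)=g$. There is a solution of $\square\rho_t=0$ with*
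$$\rho\le\rho_t\le C(1+r+t),\qquad|\nabla\rho_t|_{g(t)}\le C.$$
*Each form $\sigma$ of §3.1 satisfies $\log|\sigma|_{g(t)}\le C_\sigma\rho_t$.*

*Proof.* Define
$$T=\log\frac{\omega^n}{\omega^k(t)^n},\qquad u^k=\sqrt kf_k-\int_0^tT,\qquad W=u^k+tT+nt.$$
Then $\omega^k(t)=\omega-t\,\mathrm{Ric}(\omega)+dd^cu^k$, and direct differentiation gives
$$\square W=\operatorname{tr}_{\omega^k(t)}\omega>0.$$
On bounded time intervals $W-\sqrt kf_k$ is bounded. Hence $W\to\infty$ at $\partial\Omega_k$, and $W\ge0$.

*Upper bound for the metric.* Let $\lambda$ be the largest eigenvalue of $g^k(t)$ relative to $g$. Extend a top eigenvector to a local holomorphic field $v$ that is $g$-parallel at the given point. There $\square\log|v|^2_{g^k}\le0$, and $\Delta_{g^k}\log|v|_g^2\le0$ because $\mathrm{BK}(g)\ge0$. So $\square\log\lambda\le0$ in the barrier sense.

Initially $\log\lambda\le Ck^{-1/2}+2f_k$. The maximum principle gives
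$$\log\lambda\le k^{-1/2}(C+3W).\tag{4.1}$$

*Lower bound for the volume form.* Let $\rho^k_t$ be the bounded solution of the heat equation along $g^k(t)$ with initial value $\rho$. Since $\rho$ is psh, $\rho^k_t\ge\rho$. Bochner's formula gives $|\nabla\rho_t^k|_{g^k(t)}\le C$.

By (T1), $\Lambda=1+r^2+CW$ is a supersolution. Comparing $\rho^k_t$ with $C(a+\Lambda/a)$ for every $a>0$ gives $\rho_t^k\le C\sqrt\Lambda$.

The function $\log|\sigma|^2_{g^k(t)}=\log|\sigma|_g^2+T$ is bounded above and solves the heat equation off the zeros of $\sigma$. Initially it is at most $C_\sigma\rho$, by (3.2). Hence
$$T+\log|\sigma|_g^2\le C_\sigma\rho^k_t\le C_\sigma\sqrt{1+r^2+CW}.\tag{4.2}$$

*Passage to the limit.* The potentials $u^k$ all solve the same scalar parabolic equation, and $u^{k_0}\to\infty$ at $\partial\Omega_{k_0}$. So $u^k\le u^{k_0}+C$ on $\Omega_{k_0}$ for large $k$. On compact subsets of space-time we therefore have $W\le C+tT$.

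We can choose $\sigma$ nonzero at any point, so (4.2) bounds $W$ and $T$ above, locally and uniformly in $k$. With (4.1), the metrics $g^k(t)$ are locally uniformly equivalent to $g$. The interior estimates of [SW] then bound all derivatives and give a smooth limit. By (4.1), $g(t)\le g$.

In the limit $T\ge0$ and $W\le t(T+n)$. So (4.2) gives $T(p,t)+\rho_t(p)\le C(1+t)$, and the stated bounds follow from the gradient bound. The metric $g(t)$ is complete because $\rho_t$ is proper with bounded gradient.

Finally, the potential of any smooth flow on $X$ starting at $g$ is at most $u^k$ on $\Omega_k$. Thus the limit has the largest potential among all such flows, and so it is $G$-invariant. ∎

## 5. Preservation of nonnegative curvature

We have no curvature bound for $g(t)$ at infinity, so the tensor maximum principle is unavailable. We use a maximum principle on the space of holomorphic discs instead.

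Let $\mathbb D$ be the unit disc, and let $Y=T^*X\times\mathbb D$, with points $y=(x,\xi,w)$. Each $g_w(t)=e^{-\operatorname{Re}w}g(e^{\operatorname{Re}w}t)$ is a Kähler–Ricci flow. Put
$$K(y,t)=|\xi|^2_{g_w(t)},$$
and define $K^k$ in the same way from $g^k$. The function $K(\cdot,0)=|e^{w/2}\xi|_g^2$ is psh because $\mathrm{BK}(g)\ge0$.

**Proposition 5.1.** *$K(\cdot,t)$ is psh for every $t$. In particular, $\mathrm{BK}(g(t))\ge0$.*

This gives Theorem B(2).

### 5.1. Linear algebra and barriers

Let $\Pi=\sum\partial_{x_a}\wedge\partial_{\xi_a}$ be the holomorphic Poisson tensor on $Y$. For a Hermitian form $B$, let $\mathcal F(B)=|\Pi|_B^2$, computed with the form induced on $\Lambda^2$. This is quadratic in $B$, and nonnegative when $B\ge0$. It depends only on the restriction of $B$ to the slice $w=\text{const}$.

Use normal coordinates $x$ for a Kähler metric. Denote the horizontal, vertical and mixed blocks of $B$ on the slice by $P,Q,Z$. Then
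$$\mathcal F(B)=\sum_{a,b}\big(P_{a\bar b}Q_{a\bar b}-Z_{a\bar b}\overline{Z_{b\bar a}}\big).$$
We need the implication
$$B\ge0,\quad B\ge S\oplus vI,\quad v>0\quad\Longrightarrow\quad\mathcal F(B)\ge v\operatorname{tr}S.\tag{5.1}$$
To prove it, let $S'$ be the Schur complement of $Q$. Then $S'\ge0$, $S'\ge S$, and $B'=B-(S'\oplus0)\ge0$. Hence $\mathcal F(B)=\mathcal F(B')+\sum S'_{a\bar b}Q_{a\bar b}\ge v\operatorname{tr}S'$.

In normal coordinates for $g_w(t)$, the Levi form of $K$ on a slice is $\Theta\oplus I$. Here $\Theta$ is the curvature tensor contracted with $\xi$ and $\bar\xi$, and $\operatorname{tr}\Theta=\partial_tK$.

Fix $t_1$, $k$ and small $\varepsilon,\delta>0$. On $Y\times[0,t_1]$ define the positive proper function
$$U=K+\varepsilon\rho_{e^{\operatorname{Re}w}t}(x)+\frac{\varepsilon}{1-|w|^2}.$$
On slices, in the same coordinates,
$$dd^cU=S\oplus I,\qquad\operatorname{tr}S=\partial_tU=\mathcal F(dd^cU),\qquad|\partial U|^2\le U+C.\tag{5.2}$$

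On $T^*\Omega_k\times\mathbb D\times[0,t_1]$ we have $|\partial_tK^k|\le C_kK^k$. Put $A=4C_k+1$ and
$$\Phi=K^k-\delta e^{At}(1+K^k)^2-\frac{\delta}{1-|w|^2}.$$
Then $\Phi\le1/\delta$. Where $\Phi>0$, the number $\eta=\delta e^{At}(1+K^k)$ is at most $1$. There, in normal coordinates for $g^k_w(t)$, the Levi form of $\Phi$ on a slice is at least $(1-2\eta)\Theta^k\oplus(1-4\eta)I$.

Set $D=(1-4\eta)_+(1-2\eta)\partial_tK^k$. By (5.1) and the choice of $A$, on $\{\Phi>0\}$ we have
$$|D|\le C_k/\delta,\qquad\partial_t\Phi\le D-\delta,\qquad\mathcal F(B)\ge D\ \text{ whenever }B\ge0\text{ and }B\ge dd^c\Phi.\tag{5.3}$$

### 5.2. Proof of Proposition 5.1

Integrals below are averages over $\partial\mathbb D$. We show that
$$\int U(f,t)\ge\Phi(f(0),t)\tag{5.4}$$
for every closed holomorphic disc $f$ in $Y$ with centre over $\Omega_k$. Letting $\delta,\varepsilon\to0$ and then $k\to\infty$ gives the sub-mean value inequality for $K$.

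By Section 3, $Y$ is Stein. Embed it as a closed submanifold of some $\mathbb C^N$, with a holomorphic retraction $\pi$ from a neighbourhood.

Fix a smooth nondecreasing $\chi$ on $(-\infty,1)$ that vanishes on $(-\infty,0]$ and equals $1/(1-s)$ near $1$. For large $L$, put $\tilde U=U+\chi(U-L)$ on $\{U<L+1\}$. For $j\le3$ we have $|\chi^{(j)}(U-L)|\le C\tilde U^{j+1}$, with $C$ independent of $L$.

Consider triples $(f,s,t)$ in which:

- $t\in[0,t_1]$, and $s:\partial\mathbb D\to[t,t_1]$ is measurable;
- $f:\mathbb D\to Y\subset\mathbb C^N$ is bounded and holomorphic, with centre over $\Omega_k$;
- $U(f,s)<L+1$ almost everywhere on $\partial\mathbb D$.

All these discs lie in one compact subset of $Y$. Define
$$J(f,s,t)=\int\tilde U(f,s)-\Phi(f(0),t).$$

If (5.4) fails, then $\inf J<0$ for all large $L$. Take a minimizing sequence $(f_i,s_i,t_i)$. Then $\int\tilde U(f_i,s_i)\le1/\delta$.

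Since $K^k\to0$ at $\partial\Omega_k$, a subsequence of $(f_i(0),t_i)$ converges to a point $(y_*,t_*)$ where $\Phi>0$. Moreover $t_*>0$, because $\tilde U(\cdot,s)\ge K(\cdot,0)>\Phi(\cdot,0)$ and $K(\cdot,0)$ is psh.

Let $h_i$ be an outer function whose boundary modulus is $1$ where $U(f_i,s_i)<L$, and $\tilde U(f_i,s_i)^{-4}$ elsewhere. Then
$$0\le-\log|h_i(0)|\le\frac{4\log L}{\delta L}.\tag{5.5}$$
We damp all variations by $h_i$. By the bounds on $\chi$, small damped variations are admissible, and their Taylor remainders are bounded uniformly in $i$. Below, $o(1)$ refers to $i\to\infty$ with $L$ fixed.

*Time variation.* Decrease $t_i$ by a small $a>0$, and decrease $s_i$ by $a|h_i|$ where $\partial_t\tilde U>0$. Almost minimality gives
$$\int|h_i|(\partial_t\tilde U)_+\le\partial_t\Phi(y_*,t_*)+o(1).\tag{5.6}$$

*Space variation.* The matrices $B_i=|h_i|^2dd^c(\tilde U\circ\pi)(f_i,s_i)$ are uniformly bounded on the circle. For $V\in H^\infty(\mathbb D,\mathbb C^N)$, use the discs $\pi(f_i+\zeta h_iV)$ and average over a small circle in $\zeta$. This gives
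$$\int B_i(V,\bar V)\ge|h_i(0)|^2\,dd^c(\Phi\circ\pi)_{(y_*,t_*)}(V(0),\overline{V(0)})-o(1),\tag{5.7}$$
uniformly for $V$ in bounded sets.

A measurable unit eigenvector for the least eigenvalue of $B_i$ is the bounded a.e. limit of its Fejér means. After multiplication by a power of the disc coordinate, these means are holomorphic and vanish at $0$. The same is true after setting the eigenvector to zero where $B_i\ge0$. So (5.7) implies
$$\int\|(B_i)_-\|\to0.\tag{5.8}$$

*Factorization.* Fix $\kappa>0$. The Wiener–Masani theorem [WM] gives a matrix function $E_i$, with $E_i$ and $E_i^{-1}$ bounded and holomorphic, such that $E_i^*E_i=(B_i)_++\kappa I$ on the circle. The bounds are uniform in $i$. Taking $V=E_i^{-1}e$ in (5.7), for constant vectors $e$, yields
$$E_i(0)^*E_i(0)+o(1)I\ge|h_i(0)|^2dd^c(\Phi\circ\pi).$$

The function $(\Lambda^2E_i)\Pi(f_i)$ is bounded and holomorphic, so its squared norm satisfies the sub-mean value inequality. Use (5.3) and (5.8), and then let $\kappa\to0$. We obtain
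$$|h_i(0)|^4D(y_*,t_*)\le\int\mathcal F(B_i)+o(1).\tag{5.9}$$

*Estimating the right side.* Where $U<L$, (5.2) gives $\mathcal F(B_i)=\partial_t\tilde U$.

Where $U\ge L$, (5.2) shows that on slices $dd^c\tilde U=(\tilde S\oplus0)+O(\tilde U^4)$, with $\operatorname{tr}\tilde S=\partial_t\tilde U$ and constants independent of $L$. Let $e$ be the norm of the negative part of this Levi form. Then $\|\tilde S\|\le C((\partial_t\tilde U)_++\tilde U^4+e)$. Since $\mathcal F(\tilde S\oplus0)=0$,
$$\mathcal F(dd^c\tilde U)\le C\tilde U^4\big((\partial_t\tilde U)_++\tilde U^4+e\big).$$
Multiply by $|h_i|^4=\tilde U^{-16}$. For large $L$ we get, on the whole circle,
$$\mathcal F(B_i)\le|h_i|(\partial_t\tilde U)_++CL^{-8}+C_L\|(B_i)_-\|.$$

Combining this with (5.3), (5.6), (5.8) and (5.9) gives
$$|h_i(0)|^4D\le D-\delta+CL^{-8}+o(1).$$
Since $|D|\le C_k/\delta$, this contradicts (5.5) for large $L$. ∎

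## 6. Global coordinates

### 6.1. Reductions and estimates

**Reduction to $\mathrm{BK}>0$.** For small $t>0$, the metric $g(t)$ has irreducible restricted holonomy. Otherwise, parallel projections on the universal cover would subconverge as $t\to0$ to a nontrivial $g$-parallel projection.

It is not Ricci-flat, since with $\mathrm{BK}\ge0$ that would make it flat. It is not locally symmetric, by Myers' theorem. So its restricted holonomy is $U(n)$, by Berger's theorem.

Along a flow with $\mathrm{BK}\ge0$, the set of pairs of vectors with zero bisectional curvature is invariant under parallel transport for $t>0$. This is the Brendle–Schoen strong maximum principle, which is a local statement; see [BS] and [Wi, Appendix]. If the set were nonempty, averaging over $U(n)$ would give $R\equiv0$. Thus $\mathrm{BK}(g(t))>0$.

Since $g(t)$ is complete and $G$-invariant, **we now assume $\mathrm{BK}(g)>0$** and apply Sections 3–5 to this metric.

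**The group $G$ is compact.** Otherwise a small ball has $D$ disjoint $G$-translates, for every $D$. Interpolation in $K_X^{-m}$ gives at least $cDm^n$ independent $L^2$ holomorphic sections $s$ for large $m$, with $c$ independent of $D$. By Lemma 3.1(c), $s\sigma^m\in\mathcal A_{Cm}$. This contradicts Lemma 3.1(a). (Compare [DPS2].)

**Harnack inequalities.** Put
$$T(x,t)=\int_0^tR(x,s)\,ds,\qquad\tau(t)=T(p,t),\qquad a(t)=tR(p,t).$$
Let $\mu(x,t)$ be the least eigenvalue of $t\,\mathrm{Ric}$ relative to $g(t)$.

Proposition 5.1 says that the metrics $g(e^{\operatorname{Re}w}t)$ make the cotangent bundle Griffiths seminegative over $X\times\mathbb D$. Hence $\log|\xi|^2_{g(t)}$ is convex in $\log t$. In particular $\mu$ is nondecreasing in $t$, and so positive for $t>0$. Taking determinants gives Cao's inequality [C]:
$$\partial_t(tR)\ge0,\qquad|\partial R(v)|^2\le\mathrm{Ric}(v,\bar v)\,(\partial_tR+R/t).\tag{6.1}$$
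Integration gives, for $t<t'$,
$$tR(x,t)\le t'R(y,t')\exp\big(Cd_t(x,y)^2/(t'-t)\big).\tag{6.2}$$

Proposition 4.1 gives $\tau(t)\le C(1+t)$, so $R(p,t)\le C$ for $t\ge1$. By (6.2) and Shi's estimates, the curvature and its derivatives are bounded on $B_t(p,1)$ for $t\ge2$. By [CT, Proposition 2.1] there are local biholomorphisms from the unit ball,
$$\Phi_t:(\mathbb B,0)\to(X,p),$$
with $\Phi_t^*g(t)$ uniformly equivalent to the Euclidean metric.

**Volume.** Take $\sigma(p)\ne0$. The psh function $v=\int_0^t\log|\sigma|^2_{g(s)}ds$ satisfies
$$dd^cv\ge\omega-\omega(t),\qquad v\le Ct(1+r+t),\qquad v(p)\ge-Ct.$$
By [NT, Lemma 1.6], applied to smooth approximations, the average of $\Delta_gv$ on $B_0(p,L)$ is at most $CL^{-2}(M_v(10L)-v(p))$. So for large $t$ and $L\ge t^2$, the average of $\operatorname{tr}_\omega(\omega-\omega(t))$ is less than $\frac12$. Since $g(t)\le g$, it follows that
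$$\operatorname{vol}_tB_t(p,L)\ge\tfrac12\operatorname{vol}_0B_0(p,L).\tag{6.3}$$
Volume comparison and the Cheeger–Gromov–Taylor estimate now give
$$\operatorname{inj}_{g(t)}(p)\ge ct^{-4n}.\tag{6.4}$$

By (6.2), whether $a(t)$ is bounded does not depend on $p$. We treat the two cases separately.

### 6.2. The case of bounded $a$

Here $|\mathrm{Rm}|\le C/t$ and $|\nabla R|\le Ct^{-3/2}$ on $B_t(p,\sqrt t)$. Therefore
$$\psi(x)=\int_0^\infty(R(p,s)-R(x,s))\,ds$$
converges locally uniformly. We have $dd^cT=\mathrm{Ric}(g(t))-\mathrm{Ric}(g)$, so $dd^c\psi=\mathrm{Ric}(g)>0$. Also $\psi\le\tau(1+r^2)+C\le C\log(2+r)$.

Interpolation gives a nonconstant holomorphic function of polynomial growth. By [L2], if $\mathrm{BK}\ge0$ and the universal cover does not split, such a function forces maximal volume growth. Then (6.3) gives $\operatorname{inj}_{g(t)}(p)\ge c\sqrt t$.

The orbit $Gp$ has bounded $g(t)$-diameter, so for large $t$ its centre of mass is a fixed point of $G$. Take this point as $p$.

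Fix a large $b$. There are charts $z_k:B_k\to\mathbb B$ centred at $p$ in which $b^{-k}g(b^k)$ is uniformly equivalent to the Euclidean metric. By averaging and shrinking we take them $G$-equivariant. The sets $B_k$ exhaust $X$, and $z_{k+1}(B_k)\subset\frac12\mathbb B$.

For $0\ne\xi\in T_p^*X$, convexity shows that
$$\chi(\xi)=\lim_k k^{-1}\log|\xi|_{b^{-k}g(b^k)}$$
exists and is positive. Choose a basis $\xi_1,\dots,\xi_n$ adapted to the filtration defined by $\chi$, with exponents $\chi_1\le\dots\le\chi_n$.

The slope $t\partial_t\log|\xi|^2_{g(t)}$ is nondecreasing, and it is the Rayleigh quotient of $t\,\mathrm{Ric}$. By min–max, the eigenvalues of $t\,\mathrm{Ric}(p)$ increase to limits $\mu_1\le\dots\le\mu_n$. A limit of sums of eigenspaces gives an $l$-dimensional subspace on which all slopes are at most $\mu_l$.

The determinant has limiting slope $\sum\mu_l$. By Hadamard's inequality, $\xi_1\wedge\dots\wedge\xi_n$ therefore has exponent exactly $\sum\chi_l$. So in the chart $z_k$, the matrix of the covectors $e^{-\chi_lk}\xi_l$ and its inverse both have norm $e^{o(k)}$.

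Let $y_{k,l}$ be the linear function of $z_k$ with differential $\xi_l$ at $p$. Fix $l$ and a large $N$. We construct polynomials
$$q_k=y_{k,l}+\sum_{2\le|\alpha|<N}c_{k,\alpha}y_k^\alpha$$
with a common $(N-1)$-jet at $p$ and $\sup_{B_k}|q_k|\le e^{(\chi_l+o(1))k}$.

Proceed by induction on $|\alpha|$. Equality of jets prescribes $c_{k+1,\alpha}-c_{k,\alpha}$ in terms of lower coefficients. Cauchy's estimates bound this difference by $e^{(\chi_l-\alpha\cdot\chi+o(1))k}$. Sum from the initial index if $\chi_l\ge\alpha\cdot\chi$, and from infinity otherwise. This gives the required bounds.

For $j\le k$, Schwarz's lemma gives $|q_{k+1}-q_k|\le2^{-N(k-j)}e^{(\chi_l+o(1))k}$ on $B_j$. Thus $q_k$ converges to a function $f_l\in\mathcal O(X)$ with
$$f_l(p)=0,\qquad df_l(p)=\xi_l,\qquad\sup_{B_k}|f_l|\le e^{(\chi_l+o(1))k}.$$
Averaging the linear map $\xi_l\mapsto f_l$ over $G$ preserves these properties and makes $f=(f_1,\dots,f_n)$ equivariant.

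In the chart $z_k$, the map $(e^{-\chi_lk}f_l)_l$ and the inverse of its differential at $0$ are bounded by $e^{o(k)}$. So it is injective on a ball of radius $e^{-o(k)}$, and its image contains such a ball. Every compact subset of $X$ has size $O(2^{-k})$ in this chart, and every $\chi_l$ is positive. Hence $f$ is a biholomorphism onto $\mathbb C^n$.

### 6.3. The case $a\to\infty$

Now $T(x,t)/\log t\to\infty$ for every $x$. Powers of $t$ are therefore negligible compared with $e^{\varepsilon\tau}$.

**Step 1: all directions contract at comparable rates.** We claim that for every $g$-unit covector $\xi$ at $p$,
$$c\tau(t)-C\le\log|\xi|^2_{g(t)}\le\tau(t).\tag{6.5}$$
The upper bound follows from $g(t)\le g$.

For the lower bound, equip $\mathbb B$ with $\tilde g=\Phi_t^*g\ge c\,g_{\rm Eucl}$. Choose $\eta>0$, independent of $t$, so that $\tilde g$-balls of radius $2\eta$ centred in $\frac12\mathbb B$ are relatively compact, and $2\eta<\operatorname{inj}_g(p)$. The ball at $0$ is then a copy of $B_g(p,2\eta)$.

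Let $z$ be a linear function of Euclidean norm one, and write $|dz|_{\tilde g}(0)=e^{-\lambda}$. By Cauchy's estimate on the fixed ball,
$$u=\log|z|-M_{\log|z|}(0,\eta/2)\le\lambda+C\quad\text{on }\mathbb B.$$
By Schwarz's lemma, $u\le-2$ on $B_{\tilde g}(0,2\eta')$ for a fixed $\eta'<\eta/4$.

Apply Lemma 2.1 with $\varepsilon=1$. On $B_{\tilde g}(0,\eta')$ we have $u^h\ge-h(3\eta/4)>-2$, so the maximizers are at distance at least $\eta'$. Thus $u^h$ is uniformly strictly psh and bounded below near $0$. On $\frac12\mathbb B$ it is psh and at most $\lambda+C$.

Interpolation on $(\frac12\mathbb B,\tilde g)$ gives functions $f_1,\dots,f_n$ whose differentials at $0$ are $\tilde g$-orthonormal, with $\int|f_l|^2e^{-mu^h}dV_{\tilde g}\le C$. Here $m$ and $C$ are independent of $t$ and $z$. Their Euclidean $L^2$ norms are at most $Ce^{m\lambda/2}$. Hence
$$e^{\tau}=|df_1\wedge\dots\wedge df_n|^2_{g(t)}(p)\le Ce^{nm\lambda}.$$
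This proves (6.5).

The same argument works at every point, so $\mu(x,t)\uparrow\infty$. By Dini's theorem the convergence is locally uniform. On each compact set, therefore, $g(t)\le C_Nt^{-N}g$ for every $N$. By (6.4), the orbit $Gp$ has a centre of mass for large $t$. **We again take $p$ to be fixed by $G$.**

**Step 2: a Ricci potential and a degree.** By Step 1 and the bound on $\nabla R$, the function
$$\psi_t(x)=\int_t^\infty(R(p,s)-R(x,s))\,ds$$
converges locally uniformly. It is $G$-invariant, and $dd^c\psi_t=\mathrm{Ric}(g(t))$.

For large $s$ we have $\mathrm{Ric}\ge(6/s)g(s)$ on $B_s(p,1/s)$. So for large $t$ and $x\in B_t(p,1/t)$,
$$d_s(x,p)\le(t/s)^3d_t(x,p)\quad(s\ge t),\qquad|\psi_t(x)|\le Ct\,d_t(x,p).\tag{6.6}$$
In particular, $\psi_{t_0}\le\tau(t)+C$ on $B_t(p,1/t)$ for $t_0\le t$.

For a holomorphic function or vector field $f$, define
$$\deg f=\inf_N\limsup_{t\to\infty}\frac1{\tau(t)}\log\sup_{B_t(p,t^{-N})}|f|_{g(t)}.$$
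For large $N$ these balls lie in embedded charts, by (6.4). Cauchy's estimates give three facts.

(i) $\deg(Vf)\le\deg V+\deg f$ for a vector field $V$ and a function $f$.

(ii) The functions, and the vector fields, of degree at most $d$ form finite-dimensional spaces. Indeed, apply (6.5) to the leading Taylor coefficient at $p$. Vanishing to order exactly $k$ forces $\deg\ge ck-\frac12$.

(iii) If $\beta(y)\le2d\,y_++C$ and $\int|f|^2_{g(t_0)}e^{-\beta(\psi_{t_0})}dV_{t_0}<\infty$ for some $t_0$, then $\deg f\le d$. This uses $g(t)\le g(t_0)$ and the bound following (6.6).

By (ii), the spaces $\{V:\deg V\le d\}$ stabilize as $d\downarrow0$. So we can fix $\delta>0$ such that
$$\deg V\le2\delta\quad\Longrightarrow\quad\deg V\le0.\tag{6.7}$$

**Step 3: good times.** Fix $b\ge\max(3,3/c)$, with $c$ as in (6.5). Define $t_j$ by $\tau(t_j)=b^j$, and put $a_j=a(t_j)$ and $l_j=\log(t_{j+1}/t_j)$. Convexity in $\log t$ and (6.5) give, for large $j$,
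$$a_jl_j\le b^{j+1},\qquad\mu(p,t_j)\,l_{j-1}\ge b^{j-1}.$$
Hence $\mu(p,t_j)\ge a_{j-1}/b$.

Since $\sum l_j=\infty$, we have $a_{j+1}\le(2b)^2a_{j-1}$ for infinitely many $j$. Keep only these $j$. On $I_j=[t_j,t_{j+1}]$ we then have $a\le Ca_j$ and $\mu(p,\cdot)\ge ca$.

Divide $I_j$ into three parts of equal $\tau$-length, and let $t'_j$ be the end of the second part. By the pigeonhole principle, the first part contains a $\tau$-interval of radius $b^{j/2}$ on which $a$ varies by a factor $1+o(1)$. Let $t_j^*$ be its centre, and put
$$Q_j=R(p,t_j^*),\qquad g_j(\theta)=Q_j\,g(t_j^*+\theta/Q_j).$$
For bounded $\theta$ we have $R_{g_j}(p,\theta)\to1$. By (6.2), $\limsup R_{g_j}\le1$ on bounded sets.

Write $R_p=R(p,t)$, and let $t_j^*-\Theta/Q_j\le t\le t'_j$ with $\Theta$ fixed and $j$ large. Then $R_p\le CQ_j$. By (6.2) and Shi's estimates, on $B_t(p,cR_p^{-1/2})$ we have
$$|\mathrm{Rm}|\le CR_p,\qquad|\nabla\mathrm{Rm}|\le CR_p^{3/2},\qquad\mathrm{Ric}\ge cR_p\,g(t).\tag{6.8}$$

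The metrics $g_j(0)$ do not collapse at $p$. Otherwise there is a geodesic loop at $p$ of $g(t_j^*)$-length $o(Q_j^{-1/2})$. It is shorter than the conjugate radius, so it continues in $t$ as a geodesic loop. By (6.8) its length satisfies $d\log(\text{length})/d\tau\le-c$. At time $t'_j$ its length is at most $Q_j^{-1/2}e^{-cb^j}$. This contradicts (6.4), since $Q_j^{-1}\le t'_j$ and $\log t_j'=o(b^j)$.

A subsequence therefore converges to a complete eternal flow with $\mathrm{BK}\ge0$ and $R\le1=R(p,\theta)$. Its Ricci form is positive at $p$, hence everywhere by the strong maximum principle.

**Step 4: the limit is a soliton.** Apply (6.8) to the initial part of a minimal geodesic from $p$. The rescaled distance $d=Q_j^{1/2}d_t(x,p)$ satisfies $\partial_\tau d\le-c\min(d,1)$ up to time $t'_j$.

So for $x$ at bounded rescaled distance, $d$ decays exponentially in $\tau-\tau(t_j^*)$. By (6.8), so does $|R(x,t)-R_p|/R_p$. By (6.6), times after $t_j'$ contribute $o(1)$ to the integral defining $\psi$. Consequently $\psi_{t_j^*+\theta/Q_j}$ converges, smoothly by elliptic regularity, to
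$$\psi(x,\theta)=\int_\theta^\infty(1-R(x,\theta'))\,d\theta'\ge0.$$
This function satisfies $dd^c\psi=\mathrm{Ric}$, $\square\psi=-1$ and $\psi(p,\theta)=0$.

In the limit, (6.1) reads $|\partial R(v)|^2\le\mathrm{Ric}(v,\bar v)\,\partial_\theta R$. Integrate in $\theta$ and use Cauchy–Schwarz, noting that $\int_\theta^\infty\mathrm{Ric}(v,\bar v)\le|v|_\theta^2$. We obtain $R+|\partial\psi|^2\le1$, with equality at $p$. On the other hand,
$$\square(R+|\partial\psi|^2)=-|\nabla^{1,0}\nabla^{1,0}\psi|^2.$$
The strong maximum principle gives $\nabla^{1,0}\nabla^{1,0}\psi=0$.

Hence $\psi$ is strictly convex and proper, with at least linear growth. Its gradient field $Z$ of type $(1,0)$ is holomorphic and satisfies $|Z|\le1$. It vanishes at $p$, where $DZ=\mathrm{Ric}>0$.

**Step 5: lifting the vector field.** Write $\psi_j=\psi_{t_j^*}$, and put
$$\beta(y)=\delta\big(2y+\sqrt{1+y^2}\big).$$
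Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,0]$ and $0$ on $[\frac12,\infty)$. On the component of $\{\psi_j<L+1\}$ through $p$, let $Y_j$ be $\chi(\psi_j-L)$ times the $(1,0)$-gradient of $\psi_j$ for $g_j(0)$. Extend it by zero. For large $j$ this field is compactly supported and $G$-invariant.

We have
$$dd^c\beta(\psi_j)\ge\delta\,\mathrm{Ric}+\beta''(\psi_j)\sqrt{-1}\,\partial\psi_j\wedge\bar\partial\psi_j.$$
The first term controls the $\bar\partial$ of the gradient, which tends to zero on compact sets. The second controls the derivative of the cut-off. Therefore
$$\limsup_j\int|\bar\partial Y_j|^2_{dd^c\beta(\psi_j)}e^{-\beta(\psi_j)}dV_{g_j(0)}\le C_\delta L^{2n+3}e^{-\delta L}.$$

Take $L$ large and then $j$ large. Subtracting the minimal solution given by (T3) produces a $G$-invariant holomorphic vector field $V$ on $X$ that is $C^1$-close to $Z$ near $p$.

So $V$ has a unique zero $p'$ in a small ball about $p$. This zero is fixed by $G$, and the eigenvalues $\lambda_l$ of $DV(p')$ have positive real parts. By (iii) and (6.7), $\deg V\le0$.

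**Step 6: an open embedding.** Let $\mathcal R$ be the ring of holomorphic functions of finite degree. By (iii) and interpolation with weights $m\psi_0$, it separates points and realizes all $1$-jets. By (i) and (ii), it is a union of finite-dimensional $V$-invariant subspaces.

The Poincaré–Dulac theorem gives local coordinates $z$ at $p'$ in which $V$ is polynomial, with semisimple part $\sum\lambda_lz_l\partial_l$. Grade monomials by $\alpha\cdot\lambda$. Each graded piece is finite-dimensional and is a generalized eigenspace of $V$. A germ lying in a finite-dimensional $V$-invariant space is therefore a polynomial. So $\mathcal R$ is identified with a graded subring of $\mathbb C[z]$.

For each $l$, this subring contains a homogeneous element with linear part $z_l$. Its other terms involve only variables whose weights have smaller real part. By induction, $\mathcal R=\mathbb C[z]$.

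The compact group $G$ preserves the grading and the maximal ideal $\mathfrak m$ of $p'$. Replace the $z_l$ by a basis of a graded $G$-invariant complement of $\mathfrak m^2$ in $\mathfrak m$. These $n$ global functions still generate $\mathcal R$. Hence $z:X\to\mathbb C^n$ is an open embedding, equivariant for a linear action of $G$.

**Step 7: surjectivity.** The domain $\Omega=z(X)$ is pseudoconvex by Section 3. Suppose $y\in\partial\Omega$, and let $\delta_\Omega$ be the Euclidean distance to the boundary. Skoda's division theorem [S] gives $h_l\in\mathcal O(\Omega)$ with
$$\sum(z_l-y_l)h_l=1,\qquad|h_l|\le C(1+|z|+\delta_\Omega^{-1})^C.$$

For large $N$, the map $z\circ\Phi_t$ is bounded by $e^{C\tau}$ on $t^{-N}\mathbb B$. Its Jacobian has no zeros, and has modulus at least $c$ at the origin. Harnack's inequality for the logarithm of this modulus bounds the Jacobian below by $e^{-C\tau}$ on $\frac14t^{-N}\mathbb B$. The quantitative inverse function theorem then gives $\delta_\Omega\ge e^{-C\tau}$ on the image of $\frac18t^{-N}\mathbb B$.

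So each $h_l$ has finite degree and is a polynomial. Evaluating $\sum(z_l-y_l)h_l=1$ at $y$ gives a contradiction. Thus $\Omega=\mathbb C^n$.

In both §6.2 and §6.3 the compact group $G$ acts linearly, and a linear change of coordinates puts it in $U(n)$. This completes the proof of Theorem B. ∎

## 7. The classification

*Proof of Theorem A.* The listed quotients are complete and have nonnegative sectional curvature, so $\mathrm{BK}\ge0$.

Conversely, write the de Rham decomposition of the universal cover as
$$\tilde X=\mathbb C^l\times N\times Z_1\times\dots\times Z_m,$$
with $N$ compact and each $Z_a$ noncompact and irreducible. The deck group $\Gamma$ acts by products of holomorphic isometries, possibly permuting isometric factors.

Apply Theorem B(3) to one $Z_a$ in each holomorphic isometry class, and transport the resulting flat metric to the other members of the class. The result does not depend on the isometry used. So $\Gamma$ preserves a complete flat Kähler metric on $\mathbb C^l\times\prod Z_a\cong\mathbb C^k$.

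By Mok's theorem [M], $N$ is biholomorphic to a Hermitian symmetric space of compact type. The group $\Gamma$ acts on $N$ through a compact subgroup of $\operatorname{Aut}(N)$. Maximal compact subgroups are conjugate, so this subgroup preserves a symmetric metric. ∎

*Proof of Corollary C.* For (1), apply the soul and splitting theorems of Cheeger–Gromoll to the metric given by Theorem A.

For (2), positivity at one point forces irreducible restricted holonomy, so Theorem B applies.

The first assertion of (3) is Theorem A for $n=2$. An SCI surface is simply connected by [W, Theorem 1.2], and $\mathbb P^1\times\mathbb C$ is not SCI. ∎
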